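\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\calC}{\mathcal C}
\newcommand{\calG}{\mathcal G}
\newcommand{\calH}{\mathcal H}
\newcommand{\calO}{\mathcal O}
\newcommand{\calP}{\mathcal P}
\newcommand{\calW}{\mathcal W}
\newcommand{\calZ}{\mathcal Z}
\newcommand{\CH}{\mathit{CH}}
\newcommand{\MU}{\mathit{MU}}
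\newcommand{\BP}{\mathit{BP}}
\newcommand{\MGL}{\mathit{MGL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Des}{\operatorname{Des}}

\begin{document}
\title{Local degeneracy loci do not generate algebraic cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every codimension $c\geq 4$ there is an algebraic cycle on a smooth complex projective variety which is not an integral combination of subvarieties that are \'etale locally Schubert degeneracy loci, of any Lie type. In particular, the resolutions of such loci do not generate algebraic cobordism. We deduce this from a lower bound, given by the cohomology of a Wilson space, for the size of any list of quasi-homogeneous singularities that suffices to represent all cycles.
\end{abstract}
\maketitle

\section{Introduction}

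A degeneracy locus consists of the points of a smooth variety $X$ at which a morphism of vector bundles, or a pair of flags, fails to be in general position. The formulas of Thom--Porteous, Damon \cite{Damon} and Kempf--Laksov \cite{KempfLaksov} express its class in the Chow ring $\CH^*(X)$ through Chern classes. Hudson--Matsumura \cite{HM} lifted them to the algebraic cobordism $\Omega^*(X)$ of Levine--Morel \cite{LM}, where a singular locus is represented by a resolution. One would like to know how much of $\CH^*(X)$, or of $\Omega^*(X)$, is accounted for by loci of this kind. With rational coefficients they account for all cycles: if $X$ is projective and $z\in \CH^c(X)$, then $(c-1)!\,z$ is a combination of degeneracy loci. This is the basis of Kleiman's smoothing theorem \cite{Kleiman69}.

With integral coefficients, Chern classes need not generate the Chow ring (see \cite[\S 3.2]{KV}). This, however, may only reflect a shortage of vector bundles defined on the whole of $X$. Smooth subvarieties, and Schubert varieties of exceptional type, need not have classes in the Chern subring, and yet they are degeneracy loci near each of their points. The geometric question is therefore local. Let us call a subvariety $Z\subset X$ a \emph{local degeneracy locus} if, \'etale locally on $X$, it is the transversal preimage of a Schubert variety in a flag variety $G/P$ (Definition \ref{defLocal}). The semisimple group $G$ and the Schubert variety are arbitrary and may change from point to point, and the local descriptions need not be compatible with one another.

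The purpose of this paper is to show that even these subvarieties are not enough.

\vspace{0.3cm}
\noindent{\bf Theorem A} ({\it cf.} Theorem \ref{thmMain}).
Let $p$ be a prime and let $c\geq p+2$. There exist a smooth projective rational variety $X$ over $\CC$ and a cycle $z\in\CH^c(X)$ whose class in $H^{2c}(X;\ZZ/p)$ is not a linear combination of classes of local degeneracy loci.
\vspace{0.3cm}

Taking $p=2$, we see that for every $c\geq 4$ local degeneracy loci fail to generate $\CH^c$, whereas they generate it for $c\leq 2$. Their resolutions fail to generate $\Omega^*$, however these are chosen (Corollary \ref{corCob}). Moreover, any integer which can replace Kleiman's factor $(c-1)!$ must be divisible by all primes $p\leq c-2$. The only prime left undecided is $p=c-1$; in particular, we do not settle the case $c=3$.

Theorem A belongs to the circle of problems opened by Borel--Haefliger \cite{BH}, who asked whether algebraic classes are combinations of classes of smooth subvarieties. Below the middle dimension the answer is positive, by a theorem of Koll\'ar--Voisin \cite{KV} extending work of Hironaka \cite{Hironaka} (see \cite{Huang} for algebraic cobordism). Counterexamples outside this range were found by Hartshorne--Rees--Thomas \cite{HRT}, Benoist \cite{Benoist} and Benoist--Debarre \cite{BD}, among others. Those results rule out smooth representatives, but not determinantal ones. In fact the examples of \cite{HRT,BD} are classes of Schubert varieties and of Brill--Noether loci. In Theorem A one has to rule out infinitely many singularities at once, of unbounded multiplicity, and they are known to suffice at every prime $p\geq c$.

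We do this by measuring the size of a list of singularities. A \emph{catalogue} $\calC$ is a set of quasi-homogeneous singularities of codimension $c$ which is closed under passing to nearby points (Definition \ref{defCat}). Each $\sigma\in\calC$ lives in a vector space of some dimension $h_\sigma$ and has a maximal reductive group of symmetries $A_\sigma$. We set
\[
e_\calC(n):=\sum_{\sigma\in\calC,\ h_\sigma\leq n}\ \sum_{j=1}^n\dim H^{2j}(BA_\sigma;\QQ).
\]

\vspace{0.2cm}
\noindent{\bf Theorem B} ({\it cf.} Theorem \ref{thmBound}).
Let $c\geq 2$, let $p$ be a prime and let $k$ be the least integer such that $c\leq 1+p+\cdots+p^k$. Suppose that, on every smooth complex projective variety, every algebraic cohomology class of codimension $c$ is congruent modulo $p$ to a combination of subvarieties with singularities in $\calC$. Then there is $\varepsilon>0$, depending only on $c$ and $p$, such that
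\[
e_\calC(n)\geq \exp\big(\varepsilon\, n^{k/(k+1)}\big)\qquad\text{for all large } n.
\]
\vspace{0.1cm}

For the catalogue of Schubert singularities we show that $\log e_\calC(n)=O(\sqrt{n\log n})$. Since $k\geq 2$ precisely when $c\geq p+2$, Theorem A follows.

Although both statements concern ordinary cycles, their proofs take place in cobordism. A resolution of $Z$ lifts $[Z]$ to a cobordism class, and hence produces a ring of Landweber--Novikov classes in $H^*(X;\QQ)$. If the singularities of $Z$ lie in $\calC$, the dimension of this ring in degrees $2,\dots,2n$ is at most $e_\calC(n)$. On the other hand, we exhibit a cycle for which the ring is large \emph{whichever lift is chosen}. It is an incidence cycle on a Hilbert scheme of points. The reason is Wilson's theorem \cite{Wilson} that a self-map of the space $\Omega^\infty\Sigma^{2c}\BP\langle k\rangle$ is an equivalence as soon as it is one on the bottom homotopy group.

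Three earlier ideas enter the argument. Grant--Sz\H{u}cs \cite{GS} compared growth rates of cohomology to prove that smooth maps with multisingularities in a given finite set cannot realise all mod $2$ homology classes; the Wilson space takes the place of their Eilenberg--Mac Lane space. The principle that a characteristic class is determined by its restrictions to the symmetry groups of singularities comes from Rim\'anyi's computation of Thom polynomials \cite{Rimanyi}. Finally, the link between Hilbert schemes and the infinite loop spaces of cobordism is due to Elmanto--Hoyois--Khan--Sosnilo--Yakerson \cite{EHKSY}.

\vspace{0.1cm}
\textit{Notations and conventions:}
All varieties are quasi-projective over $\CC$, subvarieties are closed and irreducible, and points are closed. We write $H^*$ for the singular cohomology of the complex points. The \emph{degree} of a class of $H^{2c}(X;\ZZ)$ on a map $\Sph^{2c}\to X$ is its value on the fundamental class of the sphere. The set $\NN$ contains $0$. Throughout, $c\geq 2$ is an integer and $p$ is a prime.

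\section{Preliminaries on cobordism and Wilson spaces}

Let $f:\widetilde Z\to X$ be a projective morphism of smooth varieties with $\dim X-\dim \widetilde Z=c$. It defines an element of $\Omega^c(X)$, whose image in complex cobordism is classified by a map from $X$ to the space $\MU_{2c}:=\Omega^\infty\Sigma^{2c}\MU$. For a partition $\mu$, possibly empty, the associated \emph{Landweber--Novikov class} is
\[
u_\mu(f):=f_*\Big(\prod_i c_{\mu_i}\big(f^*T_X-T_{\widetilde Z}\big)\Big)\in H^{2c+2|\mu|}(X;\QQ).
\]
Let $\calP$ be the polynomial ring over $\QQ$ in variables $u_\mu$ of degree $c+|\mu|$. By the Thom isomorphism, and because the rational cohomology of $\MU_{2c}$ is freely generated by stable classes, the degree $j$ part of $\calP$ is
\begin{equation}\label{eqP}
\calP_j=H^{2j}(\MU_{2c};\QQ).
\end{equation}
Under this identification the classifying map of $f$ pulls $u_\mu$ back to $u_\mu(f)$.

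Let $k\geq 1$ be the integer determined by
\[
1+p+\cdots+p^{k-1}<c\leq 1+p+\cdots+p^k.
\]
The truncated Brown--Peterson spectrum $\BP\langle k\rangle$ has homotopy $\ZZ_{(p)}[v_1,\dots,v_k]$, with $v_i$ in degree $2(p^i-1)$, and it receives a map from $\MU$ which is the localisation $\ZZ\to\ZZ_{(p)}$ on $\pi_0$. We consider the \emph{Wilson space}
\[
\calW:=\Omega^\infty\Sigma^{2c}\BP\langle k\rangle.
\]
It is $(2c-1)$-connected and has no odd homotopy groups.

\begin{thm}[Wilson \cite{Wilson}; see also {\cite[\S 2]{CHY}} and \cite{Kuhn}]\label{thmWilson}
The groups $H_i(\calW;\ZZ_{(p)})$ are finitely generated free $\ZZ_{(p)}$-modules, and they vanish for $i$ odd. Moreover $\calW$ is atomic: a map $\calW\to\calW$ inducing an isomorphism on $\pi_{2c}$ is a homotopy equivalence.
\end{thm}

Set $w(n):=\sum_{j=1}^n\dim H^{2j}(\calW;\QQ)$.

\begin{lem}\label{lemGrowth}
There is $\varepsilon>0$ such that $w(n)\geq\exp(\varepsilon\, n^{k/(k+1)})$ for all large $n$.
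\end{lem}
\begin{proof}
The ring $H^*(\calW;\QQ)$ is polynomial, with one generator in degree $2c+2\sum_i a_i(p^i-1)$ for each $a\in\NN^k$. Put $C=c+\sum_{i=1}^k(p^i-1)$. There are $M^k$ generators with all $a_i<M$, each of degree at most $2CM$. Counting the squarefree monomials in them gives $w(CM^{k+1})\geq 2^{M^k}-1$.
\end{proof}

We will use atomicity in the following finite form.

\begin{prop}\label{propK}
For every $n\geq c$ there is a finite CW complex $K_n$, obtained from $\Sph^{2c}$ by attaching cells of larger even dimensions, with the following property. If $\zeta\in\MU^{2c}(K_n)$ is a class whose image in $H^{2c}(K_n;\ZZ)$ has degree prime to $p$ on $\Sph^{2c}$, then the image of
\[
\zeta^*:\bigoplus_{j=1}^n\calP_j\longrightarrow H^*(K_n;\QQ)
\]
has dimension $w(n)$.
\end{prop}
\begin{proof}
By Theorem \ref{thmWilson}, $\calW$ has a $p$-local cell structure with cells of even dimensions only, finitely many in each, starting with a single cell of dimension $2c$. Multiplying the attaching maps successively by integers prime to $p$, we obtain a finite complex $K_n$ whose $p$-localisation is the $2n$-skeleton of $\calW$. Thus $H^{2j}(\calW;\QQ)=H^{2j}(K_n;\QQ)$ for $j\leq n$.

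The composite $K_n\xrightarrow{\zeta}\MU_{2c}\to\calW$ factors through this skeleton. It extends to a map $\varphi:\calW\to\calW$, because the remaining cells are even and the odd homotopy groups vanish. By assumption $\varphi$ is an isomorphism on $\pi_{2c}$, so it is an equivalence. Hence $H^{2j}(\calW;\QQ)\to H^{2j}(\MU_{2c};\QQ)\to H^{2j}(K_n;\QQ)$ is bijective for $j\leq n$, and we conclude by (\ref{eqP}).
\end{proof}

\section{Characteristic classes of singular subvarieties}\label{secChar}

In this section we bound the ring generated by the Landweber--Novikov classes of a resolution in terms of the singularities being resolved. The main step is Theorem \ref{thmVanish}, which says that relations among these classes can be tested on equivariant local models.

\subsection{Catalogues}
A \emph{pair} $(X,Z)$ consists of a smooth variety $X$ and a reduced closed subscheme $Z$ of pure codimension $c$, possibly empty. A \emph{model} is a pair $\sigma=(V,Y)$ in which $V$ is a vector space and $Y\neq\emptyset$ is stable under a linear action of $\Gm$ with positive weights. We put $h_\sigma=\dim V$ and write $(\widehat V,\widehat Y)$ for the completion at the origin.

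A pair $(X,Z)$ has \emph{type} $\sigma$ at $x\in Z$ if there is a formal submersion $\rho:\widehat X_x\to\widehat V$ such that $\widehat Z_x=\rho^{-1}(\widehat Y)$. We call such a $\rho$ a \emph{chart}.

\begin{defn}\label{defCat}
A \emph{catalogue} is a set $\calC$ of models, finitely many in each dimension, such that every $\sigma=(V,Y)\in\calC$ has, at each point of $Y\setminus\{0\}$, a type $\tau\in\calC$ with $h_\tau<h_\sigma$. A \emph{$\calC$-pair} is a pair $(X,Z)$ which has a type in $\calC$ at every $x\in Z$. The \emph{depth} of $x$ is the least $h_\sigma$ among its types $\sigma\in\calC$.
\end{defn}

\begin{exm}
The single model $(\CC^c,\{0\})$ is a catalogue, whose pairs are those with $Z$ smooth. The loci of non-injective maps in $\Hom(\CC^a,\CC^{a+c-1})$, for $a\geq1$, form another one.
\end{exm}

\begin{lem}\label{lemDepth}
In a $\calC$-pair the depth is upper semicontinuous, and the points of depth $h$ form a smooth locally closed subscheme $S$ of codimension $h$ in $X$. For each connected component of $S$ there is a model $(V,Y)\in\calC$ of dimension $h$ with the following property: every point of the component has an \'etale neighbourhood $U$ with a smooth morphism $\rho:U\to V$ such that $Z_U=\rho^{-1}(Y)$ and $S_U=\rho^{-1}(0)$.
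\end{lem}
\begin{proof}
Let $x$ have depth $h$ and type $(V,Y)$ with $\dim V=h$. By Artin approximation \cite{Artin} there are a connected \'etale neighbourhood $U$ of $x$ and a smooth morphism $\rho:U\to V$ with $\rho(x)=0$ and $Z_U=\rho^{-1}(Y)$. The points of $Z_U$ outside $\rho^{-1}(0)$ have depth less than $h$, by the definition of a catalogue. At the points of $\rho^{-1}(0)$ the completed pair is isomorphic to the one at $x$, so they have the same types and the same depth as $x$. All the assertions follow.
\end{proof}

Let $\sigma=(V,Y)$ be a model and let $\calG$ be the group of automorphisms of $\widehat V$ which preserve $\widehat Y$. It is the inverse limit of its images in the jet groups of $\widehat V$, so it is pro-algebraic, and the kernel of $\calG\to\GL(V)$ is pro-unipotent. By the Levi decomposition \cite{HoMo} we can write
\[
\calG=R\rtimes A_\sigma,
\]
with $R$ pro-unipotent and $A_\sigma$ a reductive algebraic group containing the image of the given $\Gm$. In the maximal ideal $\mathfrak m$ of $\widehat V$, choose an $A_\sigma$-stable complement to $\mathfrak m^2$. It has a basis of weight vectors for $\Gm$. As the weights are positive, these are polynomials and form a system of coordinates on $V$. We may therefore assume that $A_\sigma$ is a subgroup of $\GL(V)$ preserving $Y$. Set
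\[
b_\sigma(n):=\sum_{j=1}^n\dim H^{2j}(BA_\sigma;\QQ),\qquad e_\calC(n):=\sum_{\sigma\in\calC,\ h_\sigma\leq n}b_\sigma(n).
\]

\subsection{Definition of $\Phi(X,Z)$}
We fix a catalogue $\calC$. By \cite{Temkin}, every reduced noetherian quasi-excellent scheme $Z$ over $\QQ$ has a projective resolution $\widetilde Z\to Z$ whose formation commutes with base change along regular morphisms.

\begin{defn}
For a $\calC$-pair $(X,Z)$ and $\Phi\in\calP_j$, we let $\Phi(X,Z)\in H^{2j}(X;\QQ)$ be the value of $\Phi$ on the classes $u_\mu(\widetilde Z\to X)$.
\end{defn}

A morphism $g:(X',Z')\to(X,Z)$ of $\calC$-pairs is \emph{transversal} if $Z'=g^{-1}(Z)$ and, for every $x'\in Z'$, there is a chart $\rho$ at $g(x')$ such that $\rho\circ g$ is a chart at $x'$. Smooth morphisms with $Z'=g^{-1}(Z)$ are transversal.

\begin{lem}\label{lemPull}
If $g$ is transversal, then $\Phi(X',Z')=g^*\Phi(X,Z)$.
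\end{lem}
\begin{proof}
Let $x'\in Z'$, let $x=g(x')$ and let $\rho$ be a chart as above, with values in $(V,Y)$. The morphisms from $\Spec\widehat\calO_{X,x}$ to $X$ and to $V$ are regular, and the same holds for $X'$ at $x'$. Hence both $\widetilde Z\times_XX'$ and $\widetilde{Z'}$ become the pullback of $\widetilde Y$ over $\Spec\widehat\calO_{X',x'}$. It follows that $\widetilde Z\times_XX'$ is smooth of the expected dimension and birational to $Z'$. Its birational map to $\widetilde{Z'}$ is an isomorphism, since this can be checked over the completed local rings. Thus $\widetilde{Z'}\to X'$ is a transversal base change of $\widetilde Z\to X$, and each $u_\mu$ pulls back to $u_\mu$.
\end{proof}

Let $\sigma=(V,Y)\in\calC$ and $A=A_\sigma$. As in \cite{Totaro}, choose an open subset $E$ of a representation of $A$, with complement of large codimension, such that $E\to E/A$ is a torsor over a smooth variety. We define
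\[
\Phi_\sigma:=\Phi(E\times^AV,\,E\times^AY)\in H^{2j}(BA;\QQ).
\]
For any $A$-torsor $P$ over a smooth variety, apply Lemma \ref{lemPull} to the two smooth projections of $(P\times E)\times^AV$. The one to $P\times^AV$ is an isomorphism on $H^{2j}$. This shows that $\Phi_\sigma$ does not depend on $E$ and that
\begin{equation}\label{eqAssoc}
\Phi_\sigma=0\quad\Longrightarrow\quad \Phi(P\times^AV,\,P\times^AY)=0.
\end{equation}

\subsection{Deformation to the models}
In this subsection $(X,Z)$ is a $\calC$-pair with $X$ affine and $Z\neq\emptyset$. Let $h$ be the largest depth of a point, and let $S$ be the smooth closed subscheme of the points of depth $h$.

\begin{lem}\label{lemForm}
The completion of $(X,Z)$ along $S$ is isomorphic to the completion along the zero section of a pair $(N,Z_N)$ of the following kind. Over each component of $S$ it is $(P\times^{A_\sigma}V,\,P\times^{A_\sigma}Y)$, for a model $\sigma=(V,Y)\in\calC$ with $h_\sigma=h$ and an $A_\sigma$-torsor $P$.
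\end{lem}
\begin{proof}
We treat one component at a time, with the model $\sigma$ given by Lemma \ref{lemDepth}. Since $S$ is smooth and affine, the completion $\widehat X$ along $S$ admits a retraction $r:\widehat X\to S$. Let $\rho:U\to V$ be as in Lemma \ref{lemDepth}. The completion of $U$ along $S_U$ is $\widehat X\times_SS_U$, because both are \'etale over $\widehat X$ with the same reduction. The map $(r,\rho)$ identifies it with $S_U\times\widehat V$ and carries $Z$ to $S_U\times\widehat Y$. The transition maps between these trivialisations are families of elements of $\calG$ over reduced bases. So $(\widehat X,\widehat Z)$ is associated with a $\calG$-torsor over $S$.

The group $R$ has a complete filtration by closed normal subgroups of $\calG$ whose quotients are finite-dimensional representations. Therefore the associated bundle with fibre $\calG/A_\sigma$ is the limit of a tower of torsors under vector bundles. It has a section because $S$ is affine, and this reduces the structure group to $A_\sigma$.
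\end{proof}

\begin{lem}\label{lemDef}
There are a $\calC$-pair $(D,\calZ)$ with $D$ affine, an action of $\Gm$ on it and a smooth equivariant morphism $t:D\to\Aff^1$ such that:
\begin{enumerate}
\item the fibres over $1$ and $0$ are $(X,Z)$ and $(N,Z_N)$, and their inclusions are transversal;
\item over each component of $S$, the group $\Gm$ acts on $N$ through a central cocharacter of $A_\sigma$ with no zero weight on $V$;
\item there is an invariant closed subscheme $S'\cong S\times\Aff^1$ of $D$, meeting $N$ transversally in its zero section, outside which all points of $\calZ$ have depth less than $h$.
\end{enumerate}
\end{lem}
\begin{proof}
First, $A=A_\sigma$ has a central cocharacter with positive weights on $V$. Indeed, project the given positive cocharacter to the centre of the Lie algebra of $A$. On each irreducible summand of $V$ under the identity component $A^\circ$, the projection acts by the mean of the original weights, which is positive. It remains to average over $A/A^\circ$ and to clear denominators.

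These cocharacters give a grading $\calO(N)=\bigoplus_{a\geq0}\calO(N)_a$ with $\calO(N)_0=\calO(S)$, for which the ideal of $Z_N$ is homogeneous. Using Lemma \ref{lemForm}, let $I_a\subset\calO(X)$ be the ideal of functions whose expansion along $S$ has only terms of weight at least $a$. Thus $I_a=\calO(X)$ for $a\leq0$, and $I_a\supset I_S^a$ for $a>0$. Define
\[
D:=\Spec\bigoplus_{a\in\ZZ}I_a\,t^{-a},
\]
and let $\calZ$ be given by the ideal $\bigoplus_a(I_a\cap I_Z)\,t^{-a}$. The algebra is generated by $t$ and by the $I_at^{-a}$ with $a$ between $0$ and the largest weight on the fibres of $N$, so it is of finite type. Its grading defines the action of $\Gm$. Over $t\neq0$ we obtain $(X,Z)\times\Gm$.

Modulo $t^m$, the coordinate rings of $D$ and $\calZ$ are
\[
\bigoplus_a I_a/I_{a+m}\qquad\text{and}\qquad\bigoplus_a(I_a+I_Z)/(I_{a+m}+I_Z).
\]
They depend only on the completion along $S$, so we may compute them on $(N,Z_N)$. In that case the algebra is $\big(\bigoplus_a\calO(N)_a\,t^{-a}\big)[t]\cong\calO(N)[t]$. Hence the completion of $(D,\calZ)$ along $t=0$ is that of $(N,Z_N)\times\Aff^1$. This proves that $t$ is smooth and that $(D,\calZ)$ is a $\calC$-pair, as well as (1) and (2). For (3), take $S'=\Spec\calO(S)[t]$, the closure of $S\times\Gm$. The claim on depths holds for $t\neq0$ by the choice of $S$, and for $t=0$ by the definition of a catalogue.
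\end{proof}

\subsection{The vanishing theorem}

\begin{thm}\label{thmVanish}
Let $\Phi\in\calP_j$ with $j\geq1$. If $\Phi_\sigma=0$ for all $\sigma\in\calC$ with $h_\sigma\leq j$, then $\Phi(X,Z)=0$ for every $\calC$-pair.
\end{thm}
\begin{proof}
By Lemma \ref{lemDepth} the points of depth greater than $j$ form a closed subset of codimension greater than $j$. Removing it does not change $H^{2j}$. We may thus assume that the largest depth $h$ is at most $j$, and we argue by induction on $h$. The claim is clear when $Z$ is empty.

By Jouanolou's device \cite{Jouanolou} there is a bundle of affine spaces over $X$ with affine total space. In view of Lemma \ref{lemPull}, we may then assume that $X$ is affine. Take $(D,\calZ)$ as in Lemma \ref{lemDef} and fix $M>j$. For a $\Gm$-variety $F$, write $F_M:=(\Aff^M\setminus0)\times^{\Gm}F$. Then $(D_M,\calZ_M)$ is a $\calC$-pair, and by induction its class $\Phi$ vanishes on $D_M\setminus S'_M$. If $\iota$ is the inclusion of $S'_M$, the Gysin sequence gives
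\[
\Phi(D_M,\calZ_M)=\iota_*\gamma,\qquad \gamma\in H^{2j-2h}(S'_M;\QQ).
\]
Here $S'_M$ is a line bundle over $S\times\PP^{M-1}$, so its cohomology is $H^*(S;\QQ)[\tau]/(\tau^M)$.

Let us restrict this equality to the zero section $S\times\PP^{M-1}$ of $N_M$. The inclusion $N_M\to D_M$ is transversal. Since $\Gm$ acts through the centre of $A_\sigma$, the pair $(N_M,(Z_N)_M)$ is associated with an $A_\sigma$-torsor over each component of $S\times\PP^{M-1}$. By (\ref{eqAssoc}), the left hand side restricts to $0$. The right hand side restricts to $c_h(N_M)\,\gamma$. On each component, $c_h(N_M)$ is a polynomial of degree $h$ in $\tau$ whose leading coefficient is, up to sign, the product of the weights, and so is not zero. As $\gamma$ has degree at most $j-h$ in $\tau$ and $M>j$, we deduce that $\gamma=0$.

Hence $\Phi(D_M,\calZ_M)=0$. The fibre $t=1$ provides a transversal morphism $X\to D_M$, so $\Phi(X,Z)=0$.
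\end{proof}

\begin{cor}\label{corUpper}
For every $\calC$-pair, the classes $\Phi(X,Z)$ with $\Phi\in\calP_j$ and $1\leq j\leq n$ span a space of dimension at most $e_\calC(n)$.
\end{cor}
\begin{proof}
By Theorem \ref{thmVanish}, the map $\calP_j\to H^{2j}(X;\QQ)$ factors through the image of $\calP_j$ in $\bigoplus_{h_\sigma\leq n}H^{2j}(BA_\sigma;\QQ)$.
\end{proof}

\section{An incidence cycle on the Hilbert scheme}

In this section we map the complexes $K_n$ to smooth varieties in such a way that the bottom cell is detected by an algebraic cycle. We then combine Proposition \ref{propK} with Corollary \ref{corUpper} to obtain Theorem B.

For $m\geq1$ and $r\geq2$, let $\calH_{m,r}(\PP^a)$ be the scheme of pairs $(T,u)$, where $T\subset\Aff^r$ is a finite local complete intersection of length $m$ and $u:T\to\PP^a$ is a morphism. It is open in the Hilbert scheme of $\Aff^r\times\PP^a$. Finite local complete intersections are unobstructed and smoothable, and $\PP^a$ is smooth. Hence $\calH_{m,r}(\PP^a)$ is a smooth irreducible variety in which the pairs with $T$ reduced are dense. Being birational to a symmetric power of an affine space, it is rational \cite{Mattuck}.

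Fix a point $y_0\in\PP^a$. By a \emph{stabilisation} we mean a composite of maps of two kinds. The first is the map $\calH_{m,r}\to\calH_{m,r+1}$ induced by $\Aff^r\subset\Aff^{r+1}$. The second is the map $\calH_{m,r}\to\calH_{m+1,r+1}$ which adds to $T$ the point $(0,\dots,0,1)$ and sends it to $y_0$.

The next statement is a consequence of known results in motivic homotopy theory.

\begin{prop}\label{propEven}
Every map from a sphere of odd dimension to $\calH_{m,r}(\PP^a)$ becomes null-homotopic after a stabilisation.
\end{prop}
\begin{proof}
Betti realisation sends motivic spaces over $\CC$ to spaces and preserves colimits and finite products. For a motivic spectrum $E$, let $\mathbf R(E)$ be the realisation of $\Omega^\infty E$. We use the following three facts.
\begin{enumerate}
\item[(a)] Let $F$ be the presheaf which sends $U$ to the groupoid of finite flat local complete intersection $U$-schemes with a morphism to $\PP^a$. It is a commutative monoid under disjoint union. Its group completion is motivically equivalent to $\Omega^\infty(\MGL\wedge\PP^a_+)$. This is the case of a free module in the equivalence of \cite{EHKSY} between very effective $\MGL$-modules and grouplike motivic spaces with finite syntomic transfers. Moreover $\coprod_m\operatorname{colim}_r\calH_{m,r}(\PP^a)\to F$ is a motivic equivalence, since the embeddings into $\Aff^\infty$ of a finite scheme over an affine base form an $\Aff^1$-contractible presheaf \cite[\S3.5]{EHKSY}.
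\item[(b)] The effective cover $f_q\MGL$ is a colimit of spectra $\Sigma^{2i,i}\MGL$ with $i\geq q$, and the slice $f_q\MGL/f_{q+1}\MGL$ is a finite sum of copies of $\Sigma^{2q,q}H\ZZ$ \cite{Spitzweck,Hoyois}.
\item[(c)] One has $\mathbf R(\Sigma^{2q,q}H\ZZ)\simeq K(\ZZ,2q)$ \cite{Voevodsky}.
\end{enumerate}

Let $E'\to E\to E''$ be a cofibre sequence of spectra which are connective for the homotopy $t$-structure. Then $\Omega^\infty E''$ is the homotopy quotient of $\Omega^\infty E$ by the group $\Omega^\infty E'$. Realisation preserves this quotient, so $\mathbf R(E')\to\mathbf R(E)\to\mathbf R(E'')$ is a fibre sequence. For the same reason, $\mathbf R(E)$ is $(q-1)$-connected when $E$ is $q$-connective, as it is a $q$-fold classifying space.

Fix $b\geq0$ and an odd integer $i$. By (b), $\pi_i\mathbf R(\Sigma^{2b,b}f_q\MGL)$ vanishes for large $q$. By (b), (c) and descending induction, it vanishes for all $q\geq0$. Since $\MGL\wedge\PP^a_+$ is the sum of the $\Sigma^{2b,b}\MGL$ with $0\leq b\leq a$, the space $\mathbf R(\MGL\wedge\PP^a_+)$ has no odd homotopy groups.

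Put $M_m:=\operatorname{colim}_r\calH_{m,r}(\PP^a)(\CC)$. By (a), $\mathbf R(\MGL\wedge\PP^a_+)$ is the group completion of $\coprod_mM_m$. The group completion theorem \cite{MS} gives a homology equivalence from the telescope $M_\infty$ of the stabilisations to its identity component.

Finally, $\calH_{m,r}(\PP^a)$ is simply connected. Indeed, the open subset where $T$ is reduced has the symmetric group $\mathfrak S_m$ as its fundamental group, and this surjects onto $\pi_1\calH_{m,r}(\PP^a)$. A transposition is represented by a loop in which two of the points move on a line as the roots of $x^2=\delta e^{i\theta}$, with $u$ constant. This loop bounds the disc of subschemes $x^2=b$, $|b|\leq\delta$. So $M_\infty$ is simply connected. The identity component above is then an $H$-space with $H_1=0$, hence simply connected too, and the homology equivalence is a weak equivalence. Thus $M_\infty$ has no odd homotopy groups, and the claim follows by compactness.
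\end{proof}

We now take $a=c$. Choose a hyperplane $\PP^{c-1}\subset\PP^c$ containing $y_0$, and a point $o$ outside it. Let $\pi:\mathcal T\to\calH_{m,r}(\PP^c)$ and $u:\mathcal T\to\PP^c$ be the universal family and the universal morphism. The \emph{incidence cycle} is
\[
z:=\pi_*u^*[o]\in\CH^c\big(\calH_{m,r}(\PP^c)\big).
\]
It is the class of the locus where $u(T)$ contains $o$. It is compatible with stabilisations, and it vanishes on $\calH_{m,r}(\PP^{c-1})$.

\begin{prop}\label{propReal}
For every $n\geq c$ there are $m$, $r$ and a continuous map $g:K_n\to\calH_{m,r}(\PP^c)$ such that $z$ has degree $1$ on $g|_{\Sph^{2c}}$.
\end{prop}
\begin{proof}
Let $\alpha:\PP^c\to\calH_{1,2}(\PP^c)$ send $y$ to the origin of $\Aff^2$ mapped to $y$. Then $\alpha^*z$ is the class of a point. The restriction of $\alpha$ to $\PP^{c-1}$ takes values in $\calH_{1,2}(\PP^{c-1})$. By Proposition \ref{propEven}, after a stabilisation it extends over the top cell to a continuous map $\beta:\PP^c\to\calH_{m,r}(\PP^{c-1})$. We have $\beta^*z=0$. The maps $\alpha$ and $\beta$ agree on $\PP^{c-1}$, so their top cells glue to a map $\Sph^{2c}\to\calH_{m,r}(\PP^c)$ on which $z$ has degree $1$. The other cells of $K_n$ are attached along spheres of odd dimension. By Proposition \ref{propEven} again, the map extends to $K_n$ after a further stabilisation.
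\end{proof}

\begin{thm}\label{thmBound}
Let $\calC$ be a catalogue such that $e_\calC(n)<w(n)$ for some $n$. Then there are a smooth projective rational variety $X$, a cycle $z\in\CH^c(X)$ and a continuous map $s:\Sph^{2c}\to X$ such that:
\begin{enumerate}
\item $z$ has degree $1$ on $s$;
\item for every $\calC$-pair $(X',Z)$ and every morphism $f:X\to X'$, the degree of $f^*[Z]$ on $s$ is divisible by $p$.
\end{enumerate}
\end{thm}
\begin{proof}
As $w(n)>0$, we have $n\geq c$. Take $g$ as in Proposition \ref{propReal}, and let $X$ be a smooth projective compactification of $\calH_{m,r}(\PP^c)$. Let $z$ be the closure of the incidence cycle and let $s=g|_{\Sph^{2c}}$. Then (1) holds.

Suppose that $f^*[Z]$ has degree prime to $p$ on $s$, and let $\zeta\in\MU^{2c}(K_n)$ be the pullback of $[\widetilde Z\to X']$ along $f\circ g$. By Proposition \ref{propK}, the pullbacks to $K_n$ of the classes $\Phi(X',Z)$ with $\Phi\in\calP_j$ and $1\leq j\leq n$ span a space of dimension $w(n)$. By Corollary \ref{corUpper} this dimension is at most $e_\calC(n)$, which is a contradiction.
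\end{proof}

Theorem B follows by taking $f=\operatorname{id}_X$ and applying Lemma \ref{lemGrowth}.

\section{Schubert singularities and local degeneracy loci}

Let $G$ be a semisimple group of adjoint type, with opposite Borel subgroups $B$ and $B^-$ and Weyl group $W$. For a set $J$ of simple reflections, let $P_J=L_JU_J\supset B$ and $P_J^-=L_JU_J^-\supset B^-$ be the associated parabolic subgroups. If $w$ is minimal in $wW_J$, the Schubert variety $X^w\subset G/P_J$ is the closure of $B^-wP_J/P_J$. It has codimension $\ell(w)$.

\begin{defn}\label{defLocal}
A subvariety $Z$ of a smooth variety $X$ is a \emph{local degeneracy locus} if the following holds. Every point of $Z$ has an \'etale neighbourhood $U\to X$ with a morphism $g$ from $U$ to some flag variety $G/P$ such that $Z_U=g^{-1}(X^w)$ for some $w$, and $g$ is transversal to the orbits of the stabiliser of $X^w$ in $G$.
\end{defn}

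\begin{exm}
Smooth subvarieties are local degeneracy loci, and so are the loci $X_\lambda$ in Grassmann bundles considered in \cite{HM}. The same holds for the components of the rank loci of general, symmetric or skew-symmetric morphisms of bundles which are transversal to the rank strata. Since $G$ need not be simple, transversal intersections of such loci are included.
\end{exm}

We now list the singularities that can occur. Let $\Des_L$ and $\Des_R$ denote the sets of left and right descents. A \emph{Schubert datum} is a triple $(G,v,w)$, with $v,w\in W$, such that
\[
w\leq v,\qquad \ell(w)=c,\qquad \Des_L(v)\subset\Des_L(w),\qquad \Des_R(v)\subset\Des_R(w).
\]
Let $I$ and $J$ be the complements of $\Des_L(w)$ and $\Des_R(w)$ in the set of simple reflections. The last two conditions say that $v$ is minimal in $W_IvW_J$. Inside $G/P_J$, we set
\[
V:=BvP_J/P_J,\qquad Y:=V\cap X^w.
\]

\begin{lem}\label{lemLinear}
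The pair $(V,Y)$ is a model of dimension $\ell(v)$. The connected reductive group $L:=L_I\cap vL_Jv^{-1}$ acts linearly on $V$ and preserves $Y$, and $V$ is an $L$-submodule of the Lie algebra $\mathfrak g$ of $G$.
\end{lem}
\begin{proof}
Let $\alpha>0$ be a root with $v^{-1}\alpha<0$. By the minimality of $v$, the root $\alpha$ is not a root of $L_I$, and $v^{-1}\alpha$ is not a root of $L_J$. Hence the group $U_I\cap vU_J^-v^{-1}$ acts simply transitively on $V$. It is normalised by $L$, which fixes $vP_J$. So the exponential map identifies its Lie algebra with $V$, compatibly with $L$. A regular dominant cocharacter has positive weights on it. The stabiliser of $X^w$ is $P_I^-$, which contains $L$, so $L$ preserves $Y$.

By \cite[Lemma A.4]{KL}, or rather by its analogue for $G/P_J$, which has the same proof, the action map
\begin{equation}\label{eqKL}
(U_\emptyset^-\cap vU_J^-v^{-1})\times V\longrightarrow G/P_J
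\end{equation}
is an open immersion. The first factor preserves $X^w$, so the preimage of $X^w$ is its product with $Y$. Therefore $Y$ is reduced of pure codimension $c$.
\end{proof}

Replacing $G$ by the adjoint group of the standard Levi subgroup generated by the simple reflections occurring in $v$ changes neither the cell $V$ nor the Bruhat order below $v$. So it does not change $(V,Y)$. We call a datum \emph{reduced} if all the simple reflections occur in $v$, and we let $\calC_c$ be the set of models of reduced data.

\begin{lem}\label{lemCount}
There are constants $C$ and $s$, depending only on $c$, with the following properties. For $n\geq2$ there are at most $n^C$ reduced data with $\ell(v)\leq n$. For every reduced datum, $V$ is a sum of at most $s$ irreducible $L$-modules.
\end{lem}
\begin{proof}
For a reduced datum with $\ell(v)\leq n$, the rank of $G$ is at most $n$. Each simple factor contains a descent of $v$, hence of $w$, so there are at most $c$ factors. The number of choices for $G$ is thus polynomial in $n$, and there are at most $n^c$ choices for $w$. It remains to bound the number of double cosets $W_IvW_J$ and the number of irreducible $L$-summands of $\mathfrak g$. Both can be done one simple factor at a time. The five exceptional groups contribute bounded amounts.

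Consider a classical factor. The sets $I$ and $J$ each omit at most $c$ simple reflections. So $P_I$ and $vP_Jv^{-1}$ are the stabilisers of two flags with at most $2c+1$ steps in the standard representation, self-dual in types $B$, $C$, $D$. This representation has dimension at most $2n+1$. The graded pieces of the two flags cut it into at most $(2c+1)^2$ blocks $E_\alpha$, spanned by weight vectors. The dimensions of the blocks determine the relative position of the flags, up to two possibilities in type $D$. Hence there are at most $2(2n+2)^{(2c+1)^2}$ double cosets.

The group $L$ is the image in $G$ of the connected stabiliser of the blocks. Up to its centre, it is a product of general linear groups of blocks and of at most one orthogonal or symplectic group. So each $\Hom(E_\alpha,E_\beta)$ has at most four irreducible summands, and $\mathfrak g\subset\bigoplus_{\alpha,\beta}\Hom(E_\alpha,E_\beta)$ has at most $4(2c+1)^4$.
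\end{proof}

\begin{prop}\label{propCat}
The set $\calC_c$ is a catalogue. If $Z\subset X$ is a local degeneracy locus of codimension $c$, then $(X,Z)$ is a $\calC_c$-pair.
\end{prop}
\begin{proof}
Let $g:U\to G/P$ and $w$ be as in Definition \ref{defLocal}, and define $I$ and $J$ from $w$ as above. Then $P\subset P_J$, and $X^w$ is the preimage of its image in $G/P_J$. After composing with the projection, we may assume that $P=P_J$.

The orbits of $P_I^-$ in $X^w$ are those of the points $vP_J$ for which $(G,v,w)$ is a Schubert datum. By the minimality of $v$, the cell $B^-vP_J/P_J$ is open in the corresponding orbit. Let $x\in Z_U$. Translating $g$ by an element of $P_I^-$, we may assume that $g(x)=vP_J$. Let $\rho$ be the projection to $V$ defined on the image of (\ref{eqKL}). Its fibre over the origin is $B^-vP_J/P_J$. Since $g$ is transversal to the orbit, $\rho\circ g$ is a submersion at $x$. So $(X,Z)$ has type $(V,Y)$ at $x$, which proves the second assertion.

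Now let $(G,v,w)$ be a datum. By (\ref{eqKL}), the inclusion of $V$ in $G/P_J$ is transversal to all $B^-$-orbits, hence to all $P_I^-$-orbits. So the preceding argument applies to it. A point of $Y$ other than $vP_J$ lies in a cell $B^-v'P_J/P_J$ with $v'<v$. It therefore has a type in $\calC_c$ of dimension at most $\ell(v')<\ell(v)$. Together with Lemma \ref{lemCount}, this shows that $\calC_c$ is a catalogue.
\end{proof}

The group $A_\sigma$ may be larger than the image of $L$, but we do not need to determine it.

\begin{lem}\label{lemSym}
Let $\sigma=(V,Y)$ be a model with $h_\sigma\leq n$. Suppose that $V$ is a sum of at most $s$ irreducible modules for a connected subgroup of $\GL(V)$ preserving $Y$. Then
\[
\log b_\sigma(n)\leq 3\sqrt{2sn\log_2n}.
\]
\end{lem}
\begin{proof}
The tangent space $V$ has at most $s$ composition factors under the identity component of $\calG$. The group $R$ acts trivially on each of them, so $V$ is a sum of at most $s$ irreducible $A_\sigma^\circ$-modules. Since $A_\sigma^\circ$ acts faithfully, its centre has dimension at most $s$. An irreducible summand is a tensor product of representations of the simple factors, so at most $\log_2n$ factors act non-trivially on it. Hence $A_\sigma^\circ$ has at most $s\log_2n$ simple factors.

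A simple Lie algebra has at most two fundamental invariants in any given degree. Thus $H^*(BA_\sigma^\circ;\QQ)$, which contains $H^*(BA_\sigma;\QQ)$, is a polynomial ring with at most $M:=2s\log_2n$ generators in each even degree. For every $\theta>0$ we get
\[
b_\sigma(n)\leq e^{n\theta}\prod_{i\geq1}(1-e^{-i\theta})^{-M}\leq\exp\Big(n\theta+\frac{\pi^2M}{6\theta}\Big).
\]
The choice $\theta=\sqrt{M/n}$ gives the claim.
\end{proof}

We can now prove our main result.

\begin{thm}\label{thmMain}
Let $c\geq p+2$. There are a smooth projective rational variety $X$ and a cycle $z\in\CH^c(X)$ with the following property. The class of $z$ in $H^*(X;\ZZ/p)$ lies outside the subring generated by the classes $f^*[Z]$, where $f:X\to X'$ is any morphism to a smooth variety and $Z\subset X'$ is a local degeneracy locus of any codimension.
\end{thm}
\begin{proof}
By Lemmas \ref{lemCount} and \ref{lemSym},
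\begin{equation}\label{eqSchubert}
\log e_{\calC_c}(n)\leq C\log n+3\sqrt{2sn\log_2n}.
\end{equation}
Since $c>1+p$, we have $k\geq2$. Lemma \ref{lemGrowth} then gives $\log w(n)\geq\varepsilon n^{2/3}$ for large $n$. Hence $e_{\calC_c}(n)<w(n)$ for some $n$, and Theorem \ref{thmBound} provides $X$, $z$ and a sphere on which $z$ has degree $1$. By Proposition \ref{propCat}, every class $f^*[Z]$ of codimension $c$ has degree divisible by $p$ on this sphere. Every product of two classes of positive codimension has degree $0$ on it. The theorem follows.
\end{proof}

\begin{cor}\label{corCob}
For every $c\geq4$ there is a smooth projective rational variety $X$ such that $\Omega^c(X)$ is not contained in the subalgebra generated over the Lazard ring $\LL$ by the classes $f^*[Z'\to X']$. Here $f:X\to X'$ is any morphism to a smooth variety, and $Z'$ is any projective resolution of any local degeneracy locus in $X'$.
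\end{cor}
\begin{proof}
Take $X$ as in Theorem \ref{thmMain}, with $p=2$. The natural ring homomorphism $\Omega^*(X)\to\CH^*(X)$ is surjective and commutes with pullbacks. It kills the elements of $\LL$ of non-zero degree, and it sends the class of a resolution of $Z$ to $[Z]$ \cite{LM}. So no lift of $z$ lies in the subalgebra.
\end{proof}

\begin{rem}
For $p\geq c$ the conclusion of Theorem \ref{thmMain} is false. Indeed, $(c-1)!\,z$ is a polynomial in Chern classes \cite[Example 15.3.1]{Fulton}, which may be taken to be those of globally generated bundles. It is then the pullback of a combination of Schubert classes on a product of Grassmannians. General translates of the Schubert varieties pull back to disjoint unions of local degeneracy loci \cite{Kleiman74}. So $\calC_c$ satisfies the hypothesis of Theorem B when $2\leq c\leq p$. In this range $k=1$, and (\ref{eqSchubert}) shows that the exponent $k/(k+1)$ cannot be improved.
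\end{rem}

\begin{rem}
For $c=p+1$ we still have $k=1$, so the comparison of growth rates is inconclusive. Our proof also gives no explicit bound for $\dim X$, because Proposition \ref{propEven} is a stable statement. Finally, local degeneracy loci have rational singularities, and we do not know whether subvarieties with arbitrary rational singularities always generate $\CH^*(X)$.
\end{rem}

\begin{thebibliography}{99}
\bibitem{Artin} M. Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES 36 (1969), 23--58.
\bibitem{Benoist} O. Benoist, \emph{On the subvarieties with nonsingular real loci of a real algebraic variety}, Geom. Topol. 28 (2024).
\bibitem{BD} O. Benoist and O. Debarre, \emph{Smooth subvarieties of Jacobians}, \'Epijournal G\'eom. Alg\'ebrique (2023).
\bibitem{BH} A. Borel and A. Haefliger, \emph{La classe d'homologie fondamentale d'un espace analytique}, Bull. Soc. Math. France 89 (1961), 461--513.
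\bibitem{CHY} H. Chatham, J. Hahn and A. Yuan, \emph{Wilson spaces, Snaith constructions, and elliptic orientations}, arXiv:1910.04616.
\bibitem{Damon} J. Damon, \emph{The Gysin homomorphism for flag bundles}, Amer. J. Math. 95 (1973), 643--659.
\bibitem{EHKSY} E. Elmanto, M. Hoyois, A. A. Khan, V. Sosnilo and M. Yakerson, \emph{Modules over algebraic cobordism}, Forum Math. Pi 8 (2020), e14.
\bibitem{Fulton} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.
\bibitem{GS} M. Grant and A. Sz\H{u}cs, \emph{On realizing homology classes by maps of restricted complexity}, Bull. Lond. Math. Soc. 45 (2013), 329--340.
\bibitem{HRT} R. Hartshorne, E. Rees and E. Thomas, \emph{Nonsmoothing of algebraic cycles on Grassmann varieties}, Bull. Amer. Math. Soc. 80 (1974), 847--851.
\bibitem{Hironaka} H. Hironaka, \emph{Smoothing of algebraic cycles of small dimensions}, Amer. J. Math. 90 (1968), 1--54.
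\bibitem{HoMo} G. Hochschild and G. D. Mostow, \emph{Pro-affine algebraic groups}, Amer. J. Math. 91 (1969), 1127--1140.
\bibitem{Hoyois} M. Hoyois, \emph{From algebraic cobordism to motivic cohomology}, J. Reine Angew. Math. 702 (2015), 173--226.
\bibitem{Huang} C. Huang, \emph{Smoothing low-dimensional cycles in algebraic cobordism}, arXiv:2605.04347.
\bibitem{HM} T. Hudson and T. Matsumura, \emph{Segre classes and Damon--Kempf--Laksov formula in algebraic cobordism}, arXiv:1602.05704.
\bibitem{Jouanolou} J.-P. Jouanolou, \emph{Une suite exacte de Mayer--Vietoris en $K$-th\'eorie alg\'ebrique}, in Algebraic $K$-theory I, Lecture Notes in Math. 341, Springer, 1973, 293--316.
\bibitem{KL} D. Kazhdan and G. Lusztig, \emph{Representations of Coxeter groups and Hecke algebras}, Invent. Math. 53 (1979), 165--184.
\bibitem{KempfLaksov} G. Kempf and D. Laksov, \emph{The determinantal formula of Schubert calculus}, Acta Math. 132 (1974), 153--162.
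\bibitem{Kleiman69} S. L. Kleiman, \emph{Geometry on Grassmannians and applications to splitting bundles and smoothing cycles}, Publ. Math. IH\'ES 36 (1969), 281--297.
\bibitem{Kleiman74} S. L. Kleiman, \emph{The transversality of a general translate}, Compositio Math. 28 (1974), 287--297.
\bibitem{KV} J. Koll\'ar and C. Voisin, \emph{Flat pushforwards of Chern classes and the smoothability of cycles below the middle dimension}, Ann. of Math. 200 (2024); arXiv:2311.04714.
\bibitem{Kuhn} N. J. Kuhn, \emph{Adams filtration and generalized Hurewicz maps for infinite loopspaces}, Invent. Math. 214 (2018); arXiv:1403.7501.
\bibitem{LM} M. Levine and F. Morel, \emph{Algebraic cobordism}, Springer, 2007.
\bibitem{Mattuck} A. Mattuck, \emph{The field of multisymmetric functions}, Proc. Amer. Math. Soc. 19 (1968), 764--765.
\bibitem{MS} D. McDuff and G. Segal, \emph{Homology fibrations and the ``group-completion'' theorem}, Invent. Math. 31 (1976), 279--284.
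\bibitem{Rimanyi} R. Rim\'anyi, \emph{Thom polynomials, symmetries and incidences of singularities}, Invent. Math. 143 (2001), 499--521.
\bibitem{Spitzweck} M. Spitzweck, \emph{Relations between slices and quotients of the algebraic cobordism spectrum}, Homology Homotopy Appl. 12 (2010), 335--351.
\bibitem{Temkin} M. Temkin, \emph{Functorial desingularization of quasi-excellent schemes in characteristic zero: the nonembedded case}, Duke Math. J. 161 (2012), 2207--2254.
\bibitem{Totaro} B. Totaro, \emph{The Chow ring of a classifying space}, Proc. Sympos. Pure Math. 67, Amer. Math. Soc., 1999, 249--281.
\bibitem{Voevodsky} V. Voevodsky, \emph{Motivic Eilenberg--MacLane spaces}, Publ. Math. IH\'ES 112 (2010), 1--99.
\bibitem{Wilson} W. S. Wilson, \emph{The $\Omega$-spectrum for Brown--Peterson cohomology, Part II}, Amer. J. Math. 97 (1975), 101--123.
\end{thebibliography}

\end{document}
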